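\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\D}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\RR}{\mathcal R}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\disc}{disc}

\begin{document}

\title[Instability of quasi-periodic Euler flows]{Instability of quasi-periodic solutions of the 3D Euler equations with generic forcing}
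\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time quasi-periodic solutions, close to a constant field, of the incompressible Euler equations on $\T^3$ with a small reversible force $\ep f(\omega t,x)$. Baldi and Montalto constructed these solutions and left their linear stability open. Their two-dimensional analogues are linearly stable. We prove that in three dimensions they are linearly and nonlinearly unstable, for generic $f$ and for a set of parameters of asymptotically full measure. There are infinitely many unstable Floquet exponents. The largest growth rate is of order $\ep^2$, and the number of rates above $\ep^2/R$ is of order $R^3$. The proof has two parts: (a) a KAM reduction in Lagrangian variables, which determines the $2\times2$ blocks of the normal form to second order in $\ep$, uniformly in the wave number; (b) a topological argument, based on the absence of line fields on the two-sphere, which forces a whole cone of these blocks to be unstable.
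\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the forced incompressible Euler equations
\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u+\nabla p=\ep f(\omega t,x),\qquad \dv u=0,\qquad x\in\T^3,
\end{equation}
where $\T=\R/2\pi\Z$, $\omega\in\R^\nu$, $\nu\ge0$, $\ep>0$ is small, and the force is odd: $f(-\varphi,-x)=-f(\varphi,x)$. We ask whether a quasi-periodic solution $u(\omega t,x)$ close to a constant vector $\zeta\in\R^3$ is stable. At the linear level this is a question about the system
\begin{equation}\label{lin}
\partial_tw+u\cdot\nabla w+w\cdot\nabla u+\nabla p'=0,\qquad \dv w=0 .
\end{equation}

In KAM theory such questions are decided by reducibility. One looks for a bounded invertible change of variables, quasi-periodic in time, which makes the coefficients constant, and then reads the stability off the resulting normal form. We refer to \cite{ek} for Schr\"odinger equations on tori, to \cite{bbm} for quasi-linear equations on the circle, and to \cite{blm,fgmp} for transport equations in any dimension. When the normal form is diagonal, a reversible structure makes its eigenvalues purely imaginary, and linear stability follows.

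Quasi-periodic solutions of \eqref{euler} were constructed by Baldi and Montalto \cite{bm}, for a set of $(\omega,\zeta)$ of asymptotically full measure. They reduced the linearized operator to a block-diagonal form, in which the correction to $\zeta\cdot\nabla$ at the wave number $j$ is a matrix of size $O(|j|^{-1})$. These matrices have no self-adjointness property, and for this reason linear stability was left undecided \cite[Section 1.1]{bm}. On $\T^2$ the blocks are scalars and the reduced spectrum is purely imaginary. Franzoi and Montalto \cite{fm} used this fact to prove an inviscid limit uniform in time. They identified the possible presence of eigenvalues with nonzero real part as the main obstacle to their method on $\T^3$. For the long time dynamics near quasi-periodic waves of a two-dimensional rotating fluid, see \cite{ffm}.

Instability of three-dimensional ideal flows is often proved by the short-wave criteria of \cite{fv,lh}, which detect growth that persists at infinite wave number. The decay of the blocks shows that there is no such growth here. Other results treat particular stationary flows, see for instance \cite{dai,dw}. The mechanism closest to ours is the anisotropic kinetic alpha effect of Frisch, She and Sulem \cite{fss}. It is a large-scale instability of forced viscous flows, obtained by a formal multiscale expansion. As far as we know, it has not been determined whether the blocks of \cite{bm} can be unstable. We show that, generically, infinitely many of them are.

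\medskip
\noindent{\it Notation.} Put $d=\nu+3$, $\tau=36(d+1)$, $\lambda=(\omega,\zeta)$ and
\[
\D=\omega\cdot\partial_\varphi+\zeta\cdot\nabla .
\]
The parameter $\lambda$ ranges over a fixed bounded open set $\OO\subset\R^d$. Points of $\Z^d$ are written $n=(l,k)\in\Z^\nu\times\Z^3$, and $\langle n\rangle=1+|n|$. Fourier coefficients on $\T^d$ are denoted by $\hat h(n)$. The words ``even'', ``odd'' and ``mean'' refer to the pair $(\varphi,x)$. The operators $\nabla,\dv,\curl,\Delta$ act in $x$, and $(\nabla h)_{ii'}=\partial_{i'}h_i$.

The orthogonal projection of $\R^3$ onto $k^\perp$ is $P_k$, with $P_0=I$, and $\PP$ is the Leray projector, with symbol $P_k$. We write $H^s=H^s(\T^d)$ and $H^s_x=H^s(\T^3)$, and $H^s_\sigma\subset H^s_x$ for the divergence-free fields. The Banach space of odd maps in $C^q(\T^d,\R^3)$ is $Y^q$. The set
\[
DC=\{\lambda\in\OO:\ \inf_{n\ne0}|n|^d|\lambda\cdot n|>0\}
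\]
has full measure in $\OO$.

If $A$ is a real endomorphism of a plane in $\R^3$, extended by zero on the normal line, we put
\[
\disc A=2\tr A^2-(\tr A)^2,\qquad \chi(A)=\tfrac12\sqrt{\max\{0,-\disc A\}} .
\]
Its two eigenvalues on that plane have imaginary parts $\pm\chi(A)$.

For $f\in Y^q$, $q\ge2d+3$, and $\lambda\in DC$, let $v=\D^{-1}\PP f$. Its Fourier coefficients
\[
v_n=\frac{P_k\hat f(n)}{\ii\lambda\cdot n},\qquad n\neq0,
\]
are real and satisfy $v_{-n}=v_n$ and $k\cdot v_n=0$. For $j\in\Z^3$ define
\begin{equation}\label{M}
\begin{aligned}
M(j)&=-2\sum_{n\ne0}\frac{t_n(j)}{\lambda\cdot n},\\
t_n(j)&=\frac{v_n\cdot j}{|j+k|^2}\,P_j\big[(k\cdot(j+k))v_n-(v_n\cdot j)k\big]k^TP_j ,
\end{aligned}
\end{equation}
with $t_n(j)=0$ when $j+k=0$. Finally let $\sigma=\sigma(f,\lambda)=\sup_j\chi(M(j))$.

Throughout, $S\ge2\tau$ is a fixed integer and $q=q(\nu,S)$ is sufficiently large. Our main result is the following.

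\begin{thm}\label{main}
There are a dense $G_\delta$ set $\mathcal F\subset Y^q$ and a finite dimensional space $V\subset Y^q$ of trigonometric polynomials such that, for every $f_0\in Y^q$, one has $f_0+h\in\mathcal F$ for almost every $h\in V$, and such that the following holds.

For $f\in\mathcal F$ there are Borel sets $\OO^*_\ep\subset\OO$ with $|\OO\setminus\OO^*_\ep|\to0$ as $\ep\to0$. For $\lambda\in\OO_\ep^*$, equation \eqref{euler} has a quasi-periodic solution $u$ with mean $\zeta$ and $\|u-\zeta\|_{C^S}\le\ep^{1/2}$, at which \eqref{lin} is reducible. The real parts of the Floquet exponents at the wave number $j\neq0$ are $\pm\chi_j$, with $\chi_j\ge0$, and:

(1) $\sigma>0$, and $\chi_*:=\max_j\chi_j$ satisfies $|\chi_*-\sigma\ep^2|\le C\ep^{5/2}$;

(2) for all $R\ge C$,
\[
C^{-1}R^3\le\#\{j:\ \chi_j>\ep^2/R\}\le CR^3 .
\]
The constant $C$ depends on $f$ and $\lambda$ but not on $\ep$.
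\end{thm}

Thus $\mathcal F$ is both residual and prevalent in the sense of \cite{hsy}. It contains, for example, $f=(\sin x_2,\sin x_3,0)$, see Appendix \ref{example}. We do not classify the forces outside $\mathcal F$. Some must be excluded, since a gradient force leaves $u=\zeta$ unchanged.

The instability persists in the nonlinear equation, and the escape time is determined up to an additive constant.

\begin{cor}\label{nonlinear}
Fix $f,\ep,\lambda,u$ as in Theorem \ref{main} and an integer $3\le s\le S-1$. There are $c,C>0$ such that the following holds for $0<\delta<c$, with $T_\delta=\chi_*^{-1}\log(c/\delta)$.

(1) If $\|w(0)\|_{H^s_x}\le\delta$, the solution $u+w$ of \eqref{euler} exists on $[0,T_\delta]$ and satisfies $\|w(t)\|_{H^s_x}\le C\delta\ee^{\chi_*t}$ there.

(2) For some datum with $\|w(0)\|_{H^s_x}=\delta$ one has $\|w(T_\delta)\|_{L^2_x}\ge C^{-1}$.
\end{cor}

The next corollary shows that the instability does not depend on how the solution is constructed.

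\begin{cor}\label{all}
Let $f\in\mathcal F$ and $\lambda\in\OO^*_\ep$, with $\ep$ below a threshold depending on $f$ and $\lambda$. Let $u'(\varphi,x)$ be any quasi-periodic solution of \eqref{euler} with frequency $\omega$ and mean $\zeta$. There are $c,C>0$, independent of $\ep$ and $u'$, such that:

(1) if $\|u'-\zeta\|_{H^{4d+5}}\le c$, the linearization at $u'$ has a nonzero solution with
\[
\|w(t)\|_{L^2_x}\ge c\,\ee^{(\sigma\ep^2-C\ep^{5/2})t}\|w(0)\|_{L^2_x},\qquad t\ge0;
\]

(2) if $\|u'-\zeta\|_{H^S}\le c$, then $u'=u$.
\end{cor}

The solutions of \cite{bm} have mean $\zeta$ and are $O(\ep^b)$-close to $\zeta$, $b>0$, in the Sobolev space of high index in which their Nash--Moser scheme converges. For generic forces, the stability question of \cite{bm} therefore has a negative answer.

These results rest on the following description of the normal form, which is valid for every force.

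\begin{thm}\label{red}(Reducibility)
Let $f\in Y^q$ and let $\ep$ be small enough. There is a Borel set $\OO_\ep\subset DC$, with $|\OO\setminus\OO_\ep|\le C\ep^c$ for some $c=c(\nu,S)>0$, such that the following holds for $\lambda\in\OO_\ep$. Equation \eqref{euler} has an even quasi-periodic solution $u$ with mean $\zeta$ and $\|u-\zeta\|_{C^S}\le\ep^{1/2}$. There are real isomorphisms $\Upsilon(\varphi)$ of $H^s_\sigma$, $0\le s\le S$, uniformly bounded together with their inverses, such that $w=\Upsilon(\omega t)\sum_jZ_j(t)\ee^{\ii j\cdot x}$ solves \eqref{lin} if and only if
\begin{equation}\label{blocks}
\dot Z_j=-\ii\big(\zeta\cdot j+M_\ep(j)\big)Z_j,\qquad j\cdot Z_j=0,\qquad j\in\Z^3 .
\end{equation}
The matrices $M_\ep(j)=P_jM_\ep(j)P_j$ are real, odd in $j$, and satisfy
\begin{equation}\label{key}
|M_\ep(j)-\ep^2M(j)|\le\ep^{5/2}\langle j\rangle^{-1},\qquad j\in\Z^3 .
\end{equation}
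\end{thm}

\begin{rmk}
The existence of $u$ and the reduction to blocks of size $O(|j|^{-1})$ are due to \cite{bm}. The new content of Theorem \ref{red} is \eqref{key}. This estimate must hold for all $j$ at a fixed $\ep$, so we carry out the whole construction, by a different scheme. We take two ideas from \cite{bm}: the evenness of the principal symbol combines with reversibility to give the decay of the blocks, and the resonant sets are measured through the ninth derivative of a determinant.
\end{rmk}

The paper is organized as follows.

In Section 2 we introduce an algebra of operators of order zero. In this algebra the diagonal part of a reversible operator is automatically of order $-1$. This is the source of the factor $\langle j\rangle^{-1}$ in \eqref{key}.

In Section 3 we pass to Lagrangian variables. The transport part of \eqref{lin} becomes exactly constant, and the remainder belongs to the algebra.

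In Section 4 a single iteration constructs the solution and diagonalizes the remainder by blocks. We then compute the blocks to second order. In Section 5 we estimate the measure of the excluded parameters.

In Section 6 we prove the instability. For large $j$, the matrix $|j|M(j)$ is close to a field of real endomorphisms of the tangent planes of $\mathbb S^2$. Generically this field is nowhere scalar. If all its eigenvalues were real, it would define a line field on $\mathbb S^2$, which is impossible.

The appendices contain the estimates of the nonlinear term and the example.

\section{Preliminaries}

For $r,s\ge0$ and a scalar, vector or matrix valued function on $\T^d$, put
\[
|h|_{r,s}=\sum_n\langle n\rangle^{s+1}\ee^{r|n|}|\hat h(n)|,\qquad |h|_r=|h|_{r,0}.
\]
These norms are submultiplicative, and $|h|_r$ bounds $h$ on the strip $|\operatorname{Im}(\varphi,x)|\le r$. Conversely, for $0<r\le1$, the norm $|h|_r$ is at most $Cr^{-d-1}$ times the supremum of $h$ on the strip of width $2r$.

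We consider $\varphi$-dependent operators on vector fields, written in the form
\[
A(\varphi)\big[h\,\ee^{\ii j\cdot x}\big]=\sum_{n=(l,k)}\hat A(n,j)h\ \ee^{\ii l\cdot\varphi+\ii(j+k)\cdot x},\qquad h\in\C^3 .
\]
They also act on functions of $(\varphi,x)$.

\begin{defi}
For a matrix valued function $b$ on $\Z^3$, let
\[
\osc b=\sup_{j,k\in\Z^3,\ \pm}\frac{\langle j\rangle}{\langle k\rangle}\,|b(\pm j+k)-b(j)| .
\]
For an operator $A$, let
\[
\|A\|_{r,s}=\sum_n\langle n\rangle^s\ee^{r|n|}\Big(\langle n\rangle\sup_j|\hat A(n,j)|+\osc\hat A(n,\cdot)\Big),\qquad\|A\|_r=\|A\|_{r,0}.
\]
\end{defi}

The seminorm $\osc$ is a simple relative of the T\"oplitz--Lipschitz condition used in \cite{ek}. The sign $\pm$ expresses that the principal symbol is even.

\begin{defi}
An operator $A$ is even if $\hat A(-n,-j)=\hat A(n,j)$, odd if $\hat A(-n,-j)=-\hat A(n,j)$, and real if $\hat A(-n,-j)=\overline{\hat A(n,j)}$. It is solenoidal if $A=\PP A\PP$. Its diagonal part $[A]$ is the Fourier multiplier with symbol $\hat A(0,j)$. If $A=[A]$, we call $A$ diagonal and write $A(j)$ for its symbol.
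\end{defi}

Even operators preserve the parity of functions, and odd (that is, reversible) operators change it. For functions and for operators, $\Pi_N$ keeps the coefficients with $|n|\le N$, and $\Pi_N^\perp=I-\Pi_N$. For $r'<r$ we have $\|\Pi_N^\perp A\|_{r'}\le\ee^{-(r-r')N}\|A\|_r$, and likewise for functions.

\begin{lemma}\label{alg}
(1) $\|AA'\|_{r,s}\le2\|A\|_{r,s}\|A'\|_{r,s}$ and $|Ah|_{r,s}\le\|A\|_{r,s}|h|_{r,s}$. Multiplication by a matrix function $h$ has norm $|h|_{r,s}$, and $\|\PP\|_{r,s}$ is an absolute constant.

(2) If $A$ is odd, then $\hat A(0,0)=0$ and $|\hat A(0,j)|\le\|A\|_0\langle j\rangle^{-1}$.

(3) $A(\varphi)$ is bounded on $H^s_x$, and $A$ is bounded on $H^s$, with norms at most $C_s\|A\|_{0,s}$. For a vector field $b\in H_x^3$, the commutator of $A(\varphi)$ with $b\cdot\nabla$ is bounded on $L^2_x$, with norm at most $C\|A\|_0\|b\|_{H^3_x}$.
\end{lemma}

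\begin{proof}
(1) The coefficients of $AA'$ are $\sum_{n'+n''=n}\hat A(n',j+k'')\hat A'(n'',j)$. Comparing both $b(\pm j+k+k'')$ and $b(j+k'')$ with $b(j)$, we get
\begin{equation}\label{shift}
\osc b(\cdot+k'')\le2\langle k''\rangle\osc b .
\end{equation}
Moreover $\osc(bb')\le\osc b\,\sup|b'|+\sup|b|\osc b'$. These two inequalities and $\langle n\rangle\le\langle n'\rangle\langle n''\rangle$ give the product estimate. The next two assertions are immediate. Finally, $|P_{\pm j+k}-P_j|\le C\langle k\rangle/\langle j\rangle$. This is trivial for $|k|\ge|j|/2$. Otherwise it holds because $P_j$ is even, homogeneous of degree zero and smooth away from $0$.

(2) We have $2|\hat A(0,j)|=|\hat A(0,-j)-\hat A(0,j)|\le\langle j\rangle^{-1}\osc\hat A(0,\cdot)$.

(3) The first assertion follows from $\langle j+k\rangle\le\langle j\rangle\langle k\rangle$ and its analogue on $\Z^d$. The modes $n$ of $A$ and $k'$ of $b$ contribute to the commutator the matrix
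\[
\ii(\hat b(k')\cdot j)\big(\hat A(n,j+k')-\hat A(n,j)\big)-\ii(\hat b(k')\cdot k)\hat A(n,j).
\]
Take the supremum in $j$ and sum over $n$ and $k'$, using $\sum\langle k'\rangle|\hat b(k')|\le C\|b\|_{H^3_x}$.
\end{proof}

In particular, $I+A$ is invertible in this algebra when $\|A\|_{r,s}\le1/4$. We also need a classical sublevel estimate.

\begin{lemma}\label{sub}\cite{py}
If $F$ is a real $C^9$ function on an interval and $|F^{(9)}|\ge1$, then $|\{|F|\le\eta\}|\le C\eta^{1/9}$ for all $\eta>0$, with an absolute constant $C$.
\end{lemma}

\section{Regularization}

We take as unknown the diffeomorphism which straightens the flow of $u$. For a small map $\beta:\T^d\to\C^3$, put
\[
\Phi(\varphi,x)=(\varphi,x+\beta(\varphi,x)),\qquad a=I+\nabla\beta,\qquad g=a^Ta,\qquad\Omega=\curl(a^T\D\beta).
\]
Define the errors
\[
E(\beta,f)=\PP\big[a^T(\D^2\beta-\ep f\circ\Phi)\big],\qquad e(\beta)=\det a-1,
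\]
and the operators
\[
G=I+\PP(g-I)\PP,\qquad J=\PP\circ(\Omega\times\,\cdot\,)\circ\PP,\qquad L(\beta)=JG^{-1}.
\]
The function $e(\beta)$ is a divergence, so its average in $x$ vanishes. If $\beta$ and $f$ are odd, then $a,g,e,G$ are even and $\Omega,E,J,L$ are odd.

In this section $\Phi_i=x_i+\beta_i$. One-forms in $x$ are identified with vector fields, and $\mathcal L$ is the Lie derivative of one-forms. Cartan's formula reads $\mathcal L_\eta h=\curl h\times\eta+\nabla(\eta\cdot h)$. The next statement is a form of the classical Weber transformation.

\begin{prop}\label{conj}(Conjugation)
Let $\lambda$ and $\beta$ be real, with $|\beta|_{0,3}$ small, and suppose that $E(\beta,f)=0$ and $e(\beta)=0$. Then $u=(\zeta+\D\beta)\circ\Phi^{-1}$ is a quasi-periodic solution of \eqref{euler} with mean $\zeta$. The formula
\begin{equation}\label{wz}
w=(aG^{-1}z)\circ\Phi^{-1}
\end{equation}
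is a bijection between divergence-free fields. With $\varphi=\varphi_0+\omega t$, the field $u+w$ solves the Euler equations with force $\ep f(\varphi,x)$ if and only if
\begin{equation}\label{zeq}
\partial_tz+\zeta\cdot\nabla z+Lz+\PP(\curl z\times G^{-1}z)=0 .
\end{equation}
The system \eqref{lin} corresponds to the linear part of \eqref{zeq}.
\end{prop}

\begin{proof}
The chain rule gives $\D(h\circ\Phi)=(\omega\cdot\partial_\varphi h+u\cdot\nabla h)\circ\Phi$ and $\D\det a=(\dv u\circ\Phi)\det a$. Thus $\dv u=0$. The equation $E=0$ says that the pull-back by $\Phi$ of the one-form $\omega\cdot\partial_\varphi u+u\cdot\nabla u-\ep f$ is exact, so $u$ solves \eqref{euler}. Since $\Phi$ preserves volume, the mean of $u$ is $\zeta$.

For the same reason, $\tilde w=a^{-1}(w\circ\Phi)$ is divergence-free exactly when $w$ is. The pull-back of $w$ as a one-form is $g\tilde w$. Put $z=\PP g\tilde w=G\tilde w$, which is \eqref{wz}. The pull-back of the one-form $u$ is $a^T\zeta+a^T\D\beta$, whose curl is $\Omega$.

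Now $u+w$ is a solution if and only if the one-form
\[
\partial_tw+\mathcal L_uw+(\curl u+\curl w)\times w
\]
is exact. The pull-back turns $\partial_t+\mathcal L_u$ into $\partial_t+\zeta\cdot\nabla$, and it is compatible with exterior differentiation and contraction. Hence this form pulls back to
\[
(\partial_t+\zeta\cdot\nabla)(g\tilde w)+(\Omega+\curl z)\times\tilde w .
\]
Applying $\PP$ gives \eqref{zeq}.
\end{proof}

The same operator $L$ governs Newton's method for $\beta$. Following Moser \cite{mo} and Salamon--Zehnder \cite{sz}, we write the increment in the form $a\eta$. Put
\[
\mathcal Kw=\PP[\D(gw)+\Omega\times w],
\]
so that
\begin{equation}\label{K}
\mathcal Kw=(\D+L)Gw\qquad\text{if }\dv w=0 .
\end{equation}

\begin{lemma}\label{var}
The derivatives of $E$ and $e$ with respect to $\beta$ satisfy
\[
E'[a\eta]=\mathcal K\D\eta+\PP(\curl E\times\eta),\qquad e'[a\eta]=\dv\eta+\dv(e\eta).
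\]
\end{lemma}

\begin{proof}
Let $\vartheta=\sum_i(\D\beta_i)\,{\rm d}\Phi_i$ and $\phi=\sum_i(f_i\circ\Phi)\,{\rm d}\Phi_i$. Since $\D\vartheta=a^T\D^2\beta+\frac12\nabla(\D\beta\cdot\D\beta)$, we have $E=\PP(\D\vartheta-\ep\phi)$. The variation of $\Phi_i$ is $\eta\cdot\nabla\Phi_i$, and that of $\D\beta_i$ is $\eta\cdot\nabla\D\beta_i+\D\eta\cdot\nabla\Phi_i$. Therefore the variations of $\phi$ and $\vartheta$ are $\mathcal L_\eta\phi$ and $\mathcal L_\eta\vartheta+g\D\eta$. By Cartan's formula,
\[
E'[a\eta]=\PP\big[\D(g\D\eta)+\D(\Omega\times\eta)-\ep\curl\phi\times\eta\big].
\]
This is the first identity, because $\curl E=\D\Omega-\ep\curl\phi$. The second follows from $\nabla(a\eta)=a\nabla\eta+(\eta\cdot\nabla)a$ and Jacobi's formula.
\end{proof}

\section{Diagonalization}

Let $\kappa$ be a large integer, let $q=4\kappa+d+1$, and let $f\in Y^q$. For $m\ge0$ put
\[
N_0=\ep^{-1/(\kappa+1)},\quad N_{m+1}=N_m^{3/2},\quad\ep_m=N_m^{-\kappa},\quad r_m=N_m^{-1/2},\quad\rho_m=N_m^{-\tau-2}.
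\]
Thus $\ep_0=N_0\ep$ and $\ep_{m+1}=\ep_m^{3/2}$. We approximate the force by $f^{(m)}=\Pi_{1/r_m}f$. Since $|\hat f(n)|\le C\langle n\rangle^{-q}$,
\begin{equation}\label{fm}
\begin{aligned}
&|f^{(m)}|+|\nabla f^{(m)}|+|\nabla^2f^{(m)}|\le C&&\text{on the strip of width }4r_m,\\
&|f^{(m+1)}-f^{(m)}|\le C\ep_m^2&&\text{on the strip of width }4r_{m+1}.
\end{aligned}
\end{equation}

\subsection{Iterative reduction}

We start from $\OO_0=\OO$, $\beta_0=0$, $U_0=I$, $B_0=0$. Given a diagonal operator $B_m$, define linear maps on $3\times3$ matrices by
\[
T_m(n,j)X=\ii(\lambda\cdot n)X+B_m(j+k)X-XB_m(j),
\]
and put
\begin{equation}\label{Om}
\OO_{m+1}=\big\{\lambda\in\OO_m:\ |T_m(n,j)^{-1}|\le N_m^\tau\ \text{ for all }0<|n|\le N_m,\ j\in\Z^3\big\}.
\end{equation}
Let $\UU_m$ and $\UU_m^+$ be the open $\rho_m$-neighborhoods in $\C^d$ of $\OO_m$ and $\OO_{m+1}$, respectively. Then $\UU_{m+1}\subset\UU_m^+\subset\UU_m$.

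\begin{prop}\label{iter}(Iterative reduction)
There is $C_0=C_0(d)$ such that, if $\kappa$ is large enough in terms of $d$ and $\ep$ is small enough, the following holds for all $m\ge0$.

$(1)_m$ There are an odd function $\beta_m$, an even solenoidal operator $U_m-I$, and an odd solenoidal diagonal operator $B_m$, holomorphic in $\lambda\in\UU_m$ and real for real $\lambda$, such that
\[
U_m^{-1}\big(\D+L(\beta_m)\big)U_m=\D+B_m+\RR_m
\]
and, on $\UU_m$,
\[
|E(\beta_m,f^{(m)})|_{r_m}+|e(\beta_m)|_{r_m}+\|\RR_m\|_{r_m}\le\ep_m .
\]

$(2)_m$ For $i<m$ the following increments are holomorphic on $\UU_i^+$, real for real $\lambda$, and satisfy there
\[
|\beta_{i+1}-\beta_i|_{r_i/4}+\|U_{i+1}-U_i\|_{r_i/4}+\|B_{i+1}-B_i\|_0\le N_i^{C_0}\ep_i .
\]
\end{prop}

\subsection{Proof of Proposition \ref{iter}}

For $m=0$ the only nonzero error is $E=-\ep\PP f^{(0)}$, whose norm is at most $C\ep\le\ep_0$.

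Assume $(1)_m$ and $(2)_m$. We drop the index $m$, except in $\ep_m$, and mark the objects of the next step by $+$. We write $X\preceq Y$ if $X\le N^CY$ with $C$ depending only on $d$. Multiplicative constants depending on $f,\OO,\kappa$ are absorbed by one power of $N$ when $\ep$ is small.

Sum the increments in $(2)_m$ and use Cauchy estimates in $\lambda$. For large $\kappa$ this gives, uniformly in $m$ and on $\UU_m$,
\begin{equation}\label{small}
|\beta|_{2r,3}+|\partial_\lambda\beta|_{2r}+\|U-I\|_{2r}+\|B\|_0+\|\partial_\lambda B\|_0=o(1)\qquad(\ep\to0).
\end{equation}
Hence $U^{\pm1}$ and $G^{\pm1}$ are close to $I$ in the norm $\|\cdot\|_r$. Since $\beta$ is real for real arguments and $\rho\le r$, it also follows that
\begin{equation}\label{strip}
\Phi\text{ maps the strip of width $2r$ into the strip of width $3r$.}
\end{equation}

If $\lambda\in\UU_m^+$, then $T(n,j)$ differs from its value at a point of $\OO_{m+1}$ by at most $(N+1)\rho\le\frac12N^{-\tau}$. Thus
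\begin{equation}\label{Tinv}
|T(n,j)^{-1}|\le2N^\tau,\qquad0<|n|\le N,\quad j\in\Z^3 .
\end{equation}
By Lemma \ref{alg}(2), $B(0)=0$ and $B(j)\to0$ as $j\to\infty$. Letting $j\to\infty$, and then taking $j=0$, we obtain
\begin{equation}\label{first}
|\lambda\cdot n|^{-1},\ \big|(\ii\lambda\cdot n+B(k))^{-1}\big|\le2N^\tau,\qquad0<|n|\le N .
\end{equation}
All new objects below are defined on $\UU_m^+$. By construction they are holomorphic, and real for real $\lambda$.

\subsubsection{The correction of the solution}

Put
\[
\eta_1=-\nabla\Delta^{-1}e,\qquad h=-E-\mathcal K\D\eta_1 .
\]
Both fields are odd, $h$ is divergence-free, and $|\eta_1|_{r/2}+|h|_{r/2}\preceq\ep_m$. The field $U^{-1}h$ is odd, so it has zero mean. By \eqref{first}, the equation
\[
(\D+B)Z=\Pi_NU^{-1}h
\]
has an even divergence-free solution $Z=\Pi_NZ$, whose mean is an arbitrary vector of $\C^3$. Since $G^{-1}U$ is close to $I$, there is a unique choice of this vector for which $w=G^{-1}UZ$ has zero mean. Define
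\[
\eta=\eta_1+\D^{-1}\Pi_Nw,\qquad\beta_+=\beta+a\eta .
\]
Then $\eta$ and $\beta_+$ are odd, $\dv\eta=-e$, and
\[
|Z|_{r/2}+|w|_{r/2}+|\eta|_{r/2}+|\beta_+-\beta|_{r/2}\preceq\ep_m .
\]
By \eqref{K},
\[
\mathcal Kw=U(\D+B+\RR)Z=h-U\Pi_N^\perp U^{-1}h+U\RR Z .
\]
Lemma \ref{var} therefore gives
\begin{align*}
E+E'[a\eta]&=\PP(\curl E\times\eta)+U\RR Z-U\Pi_N^\perp U^{-1}h-\mathcal K\Pi_N^\perp w,\\
e+e'[a\eta]&=\dv(e\eta).
\end{align*}
Since $\ee^{-Nr/6}=\ee^{-\sqrt N/6}\le\ep_m$, both right-hand sides are $\preceq\ep_m^2$ in the norm $|\cdot|_{r/4}$.

By \eqref{strip}, for $0\le t\le1$ the map associated with $\beta+ta\eta$ sends the strip of width $r/4$ into that of width $4r$. By \eqref{fm}, the second derivatives in $t$ of $E(\beta+ta\eta,f^{(m)})$ and $e(\beta+ta\eta)$ are then $\preceq\ep_m^2$ in the norm $|\cdot|_{r/8}$. This bounds the Taylor remainders.

The estimate of $\beta_+-\beta$ yields \eqref{strip} at the step $m+1$, on $\UU_{m+1}$. The second line of \eqref{fm} now allows us to replace $f^{(m)}$ by $f^{(m+1)}$. Altogether, on $\UU_{m+1}$,
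\begin{equation}\label{newE}
|E(\beta_+,f^{(m+1)})|_{r_+}+|e(\beta_+)|_{r_+}\preceq\ep_m^2 .
\end{equation}

\subsubsection{The reducibility step}

We have $U^{-1}(\D+L(\beta_+))U=\D+B+\RR'$, where
\[
\RR'=\RR+U^{-1}\big(L(\beta_+)-L(\beta)\big)U .
\]
This operator is odd and solenoidal, and $\|\RR'\|_{r/4}\preceq\ep_m$ by Lemma \ref{alg}(1).

\begin{lemma}(Homological equation)
The equation
\[
(\D+B)\Psi-\Psi(\D+B)+\Pi_N\RR'=[\RR']
\]
has an even solenoidal solution with $\|\Psi\|_{r/4}\preceq\ep_m$.
\end{lemma}

\begin{proof}
Put $\hat\Psi(n,j)=-T(n,j)^{-1}\hat\RR'(n,j)$ for $0<|n|\le N$, and $\hat\Psi(n,j)=0$ otherwise. This solves the equation. Since $T(-n,-j)=-T(n,j)$, the operator $\Psi$ is even. The map $T(n,j)$ preserves the space $\{X:X=P_{j+k}XP_j\}$, and hence so does its inverse. Thus $\Psi$ is solenoidal.

By \eqref{shift}, $\osc T(n,\cdot)\le3\langle k\rangle\|B\|_0\le N$. The resolvent identity and \eqref{Tinv} give $\osc T(n,\cdot)^{-1}\le4N^{2\tau+1}$. Therefore $\|\Psi\|_{r/4}\le CN^{2\tau+1}\|\RR'\|_{r/4}$.
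\end{proof}

Let $U_+=U(I+\Psi)$ and $B_+=B+[\RR']$. Then
\[
\RR_+=(I+\Psi)^{-1}\big(\Pi_N^\perp\RR'+\RR'\Psi-\Psi[\RR']\big),\qquad\|\RR_+\|_{r/8}\preceq\ep_m^2 .
\]
All increments are $\preceq\ep_m$. The exponent was obtained using only $(1)_m$ and \eqref{small}, so it does not depend on $C_0$ or $\kappa$. We take it as $C_0$, which gives $(2)_{m+1}$. By \eqref{newE}, the new errors are at most $N^C\ep_m^2$, and this is at most $\ep_{m+1}$ if $\kappa\ge2C$. Hence $(1)_{m+1}$ holds. \qed

\subsection{Diagonalization theorem}

Let $\OO_\ep=DC\cap\bigcap_m\OO_m$ and $S_1=S+10\tau$.

\begin{thm}\label{diag}(Diagonalization)
Let $\kappa$ be large enough in terms of $d$ and $S$, and let $\ep$ be small. For $\lambda\in\OO_\ep$, the sequences $\beta_m,U_m,B_m$ converge to real limits $\beta,U,B$ with the same symmetries, and:

(1) $E(\beta,f)=0$, $e(\beta)=0$, $U^{-1}(\D+L(\beta))U=\D+B$, and
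\[
|\beta|_{0,S_1}+\|U-I\|_{0,S_1}\le\ep^{3/4};
\]

(2) $|(\ii\lambda\cdot n+B(k))^{-1}|\le\ep^{-1/4}|n|^{3\tau/2}$ for $n\ne0$;

(3) $B(j)=\ii M_\ep(j)$, where $M_\ep(j)$ is real and satisfies \eqref{key}.
\end{thm}

\begin{proof}
Write $O_*(\ep^i)$ for a quantity bounded by $N_0^C\ep^i$, where $C$ depends only on $d$ and $S$. At the end we choose $\kappa$ so large that $N_0^C\le\ep^{-1/4}$ for the finitely many exponents $C$ which occur.

(1) We have $\langle n\rangle^{S_1}\le Cr_m^{-S_1}\ee^{r_m|n|/4}$. By Proposition \ref{iter}, the increments are summable in the norms with indices $(0,S_1)$, and their sum is $O_*(\ep)$. The equations follow by passing to the limit.

(2) Let $m$ be the least index with $|n|\le N_m$. Then $N_m\le N_0|n|^{3/2}$ and $\|B-B_m\|_0\le\frac14N_m^{-\tau}$. The assertion follows from \eqref{first}. In the same way,
\begin{equation}\label{dio}
|\lambda\cdot n|^{-1}\le2N_0^\tau|n|^{3\tau/2}.
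\end{equation}

(3) Since $B$ is real and odd, its symbol is purely imaginary. The expansions below hold in the norms with indices $(0,s)$, starting from $s=S_1$. By \eqref{dio}, each application of $\D^{-1}$ lowers $s$ by $3\tau/2$. Estimating $f\circ\Phi-f$ through $C^s$ norms lowers it by at most $d+2$. The total loss is less than $10\tau$.

The equations $E=0$ and $e=0$ give
\[
\D^2\PP\beta=\ep\PP f+O_*(\ep^2),\qquad\dv\beta=O_*(\ep^2).
\]
Since $\beta$ has zero mean, $\beta=\ep\gamma+O_*(\ep^2)$ with $\gamma=\D^{-1}v$. Using $\curl v\times w=(\nabla v-\nabla v^T)w$, we find
\begin{equation}\label{Jg}
\begin{aligned}
J&=\ep\,\PP(\nabla v-\nabla v^T)\PP+O_*(\ep^2),\\
G-I&=\ep\,\PP(\nabla\gamma+\nabla\gamma^T)\PP+O_*(\ep^2).
\end{aligned}
\end{equation}
As $\Omega$ is a curl, $[J]=0$ exactly. Hence $[L]=-[J(G-I)]+O_*(\ep^3)$.

Put $X=U-I$. The conjugation in (1) reads
\[
(\D X-X\D)+L+LX=B+XB .
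\]
Its diagonal part is $B=[L]+[LX]-[X]B$, so $B=O_*(\ep^2)$. Its other coefficients give $X-[X]=-\D^{-1}J+O_*(\ep^2)$, where $\D^{-1}J$ denotes the operator with coefficients $\hat J(n,j)/(\ii\lambda\cdot n)$. Since $[L][X]$ and $[X]B$ are $O_*(\ep^3)$, it follows from \eqref{Jg} that
\begin{equation}\label{B2}
\begin{aligned}
B&=-\big[J(G-I+\D^{-1}J)\big]+O_*(\ep^3)\\
&=-2\ep^2\big[\PP(\nabla v-\nabla v^T)\PP(\nabla\gamma)\PP\big]+O_*(\ep^3).
\end{aligned}
\end{equation}

The coefficient of $\nabla\gamma$ at $n$ is $v_nk^T/(\lambda\cdot n)$. That of $\nabla v-\nabla v^T$ at $-n$ is $-\ii(v_nk^T-kv_n^T)$. The main term of \eqref{B2} therefore has the symbol
\[
2\ii\ep^2\sum_{n\ne0}\frac1{\lambda\cdot n}P_j(v_nk^T-kv_n^T)P_{j+k}v_nk^TP_j .
\]
For $j+k\ne0$ we have $P_{j+k}v_n=v_n-(v_n\cdot j)(j+k)/|j+k|^2$, which gives
\[
P_j(v_nk^T-kv_n^T)P_{j+k}v_nk^TP_j=-t_n(j)-|v_n|^2P_jkk^TP_j .
\]
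For $j+k=0$ both sides vanish. The contributions of the last term cancel between $n$ and $-n$. So the symbol is $\ii\ep^2M(j)$.

Both $B$ and the main term of \eqref{B2} are odd, and hence so is the remainder. Lemma \ref{alg}(2), applied to this remainder, gives \eqref{key}.
\end{proof}

\section{Measure estimates}

\begin{thm}\label{meas}
One has $|\OO\setminus\OO_\ep|\le C\ep^{1/(\kappa+1)}$.
\end{thm}

\begin{proof}
It suffices to show that $|\OO_m\setminus\OO_{m+1}|\le CN^{-1}$, where $N=N_m$.

First remove the parameters with $|\lambda\cdot n|<N^{-d}$ for some $0<|n|\le N$. Their measure is at most $C\sum_{0<|n|\le N}N^{-d}|n|^{-1}\le CN^{-1}$. If $|j|>N^{d+1}$, Lemma \ref{alg}(2) and \eqref{small} give $|B_m(j)|+|B_m(j+k)|\le\frac12N^{-d}$. For such $j$, the remaining parameters satisfy the inequality in \eqref{Om}. This leaves at most $CN^{4d+3}$ pairs $(n,j)$.

Next we extend $B_m$ from $\OO_m$ to $\R^d$. Choose smooth functions $\psi_i$ which equal $1$ on $\OO_{i+1}$, are supported in its real $\rho_i/2$-neighborhood, and satisfy $\|\psi_i\|_{C^9}\le C\rho_i^{-9}$. Replace $B_m$ by $\sum_{i<m}\psi_i(B_{i+1}-B_i)$. The new symbol is still purely imaginary. By $(2)_m$ and Cauchy estimates, its $C^9$ norm in $\lambda$ is $o(1)$, uniformly in $m$ and $j$, if $\kappa$ is large.

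Fix $(n,j)$ and consider a line $\lambda=\lambda'+tn/|n|$ with $\lambda'\perp n$. If $|t||n|>1$, then $|T_m(n,j)^{-1}|\le2$. On the interval $|t||n|\le1$, the determinant of the real $9\times9$ matrix $-\ii T_m(n,j)$ is
\[
F(t)=(t|n|)^9+\sum_{i=0}^8c_i(t)(t|n|)^i,\qquad\|c_i\|_{C^9}=o(1).
\]
Hence $|F^{(9)}|\ge1$ there, and $|T_m(n,j)^{-1}|\le C/|F|$ by Cramer's rule. By Lemma \ref{sub} and Fubini's theorem, the pair $(n,j)$ excludes a set of measure at most $CN^{-\tau/9}=CN^{-4d-4}$. Summing over the pairs completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Combine Theorems \ref{diag} and \ref{meas} with Proposition \ref{conj}, and put
\[
\Upsilon Z=(aG^{-1}UZ)\circ\Phi^{-1}.
\]
By Theorem \ref{diag}(1) and Lemma \ref{alg}(3), the operators $\Upsilon^{\pm1}$ are bounded uniformly in $\ep$ and $\varphi$ on the divergence-free fields of $H^s_x$, and on those of $H^s$, for $0\le s\le S$.
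\end{proof}

\section{Instability}

\subsection{The blocks at high wave numbers}

For $\xi\in\mathbb S^2$, $k\in\Z^3$ and a real symmetric matrix $W$ with $Wk=0$, put
\[
\Gamma_k(\xi;W)=P_\xi\big[(|k|^2-2(k\cdot\xi)^2)W\xi+2(k\cdot\xi)(\xi\cdot W\xi)k\big]k^TP_\xi .
\]
For $\lambda\in DC$ define
\begin{equation}\label{Mstar}
M_*(\xi)=-2\sum_{n\ne0}\frac{\Gamma_k(\xi;v_nv_n^T)}{\lambda\cdot n},\qquad
\mu=\sum_{n\ne0}\frac{\langle n\rangle^4|v_n|^2}{|\lambda\cdot n|}.
\end{equation}
We have $\mu\le C_\lambda\|f\|_{C^q}^2$. The matrix $M_*(\xi)$ is a real endomorphism of $\xi^\perp=T_\xi\mathbb S^2$. It is a polynomial of bounded degree in $\xi$, with coefficients $O(\mu)$ which depend continuously on $f$.

\begin{lemma}\label{asym}
For $j\ne0$ one has $\big||j|M(j)-M_*(j/|j|)\big|\le C\mu|j|^{-1}$.
\end{lemma}

\begin{proof}
Let $\xi=j/|j|$. Then $t_n(j)=|j|^2F(k/|j|)$, where
\[
F(y)=\frac{v_n\cdot\xi}{|\xi+y|^2}P_\xi\big[(y\cdot\xi+|y|^2)v_n-(v_n\cdot\xi)y\big]y^TP_\xi .
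\]
The Taylor series of $F$ at $0$ starts with a quadratic term $F_2$. Its cubic term, evaluated at $k$, is $\Gamma_k(\xi;v_nv_n^T)$. For $|k|\le|j|/2$ it follows that
\[
\big|t_n(j)-F_2(k)-|j|^{-1}\Gamma_k(\xi;v_nv_n^T)\big|\le C|v_n|^2|k|^4|j|^{-2}.
\]
For $|k|>|j|/2$ each of the three terms obeys this bound separately. Indeed, $|t_n(j)|\le2|v_n|^2|k|^2$ because $v_n\cdot j=v_n\cdot(j+k)$. Divide by $\lambda\cdot n$ and sum. The terms $F_2(k)$ are even in $n$, so they cancel.
\end{proof}

\begin{lemma}\label{top}
Let $A(\xi)$ be a continuous field of real endomorphisms of $T_\xi\mathbb S^2$ which is nowhere a multiple of the identity. Then $\disc A(\xi)<0$ for some $\xi$.
\end{lemma}

\begin{proof}
Suppose that the traceless symmetric part of $A$ never vanishes. Then its positive eigenspace is a continuous line field on $\mathbb S^2$, which is impossible. At a point where this part vanishes, $A(\xi)$ is the map $b\mapsto c_1b+c_2\,\xi\times b$. By hypothesis $c_2\ne0$, so $\disc A(\xi)=-4c_2^2<0$.
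\end{proof}

\subsection{Generic forces}

Let $\Lambda(f)$ be the Borel set of those $\lambda\in DC$ for which $\min_\xi\disc M_*(\xi)<0$. Define
\[
\mathcal F=\{f\in Y^q:\ |\OO\setminus\Lambda(f)|=0\}.
\]
Being scalar is a condition of codimension three on a $2\times2$ matrix, whereas $\mathbb S^2$ has dimension two. The next lemma supplies the transversality needed to use this count. We call $k\ne0$ admissible for $\xi$ if $(k\cdot\xi)^2/|k|^2\notin\{0,\frac12,1\}$.

\begin{lemma}\label{onto}
If $k$ is admissible for $\xi$, the range of the linear map $W\mapsto\Gamma_k(\xi;W)$ is $\{bk^TP_\xi:\ b\in\xi^\perp\}$.
\end{lemma}

\begin{proof}
By homogeneity we may take $|k|=1$. Write $\xi=ck+s\mathbf e_1$, where $\mathbf e_1,\mathbf e_2$ is an orthonormal basis of $k^\perp$. Since $s\ne0$, the vector $W\xi$ ranges over all of $k^\perp$. The map
\[
y\mapsto P_\xi\big[(1-2c^2)y+2c(\xi\cdot y)k\big]
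\]
sends $\mathbf e_2$ to $(1-2c^2)\mathbf e_2$ and $\mathbf e_1$ to $-c(c\mathbf e_1-sk)$. It is therefore an isomorphism from $k^\perp$ onto $\xi^\perp$.
\end{proof}

\begin{prop}\label{gen}(Genericity)
The set $\mathcal F$ is a dense $G_\delta$ in $Y^q$. There is a finite dimensional space $V$ of trigonometric polynomials such that, for every $f_0\in Y^q$, one has $f_0+h\in\mathcal F$ for almost every $h\in V$.
\end{prop}

\begin{proof}
Rational directions are dense and $\mathbb S^2$ is compact. Hence there is a finite set $\Sigma\subset\Z^3$ of pairwise non-parallel vectors with the following property: for every $\xi$ it contains two admissible vectors $k,k'$ such that $P_\xi k$ and $P_\xi k'$ are independent. Let $V$ be spanned by the fields $b\sin(k\cdot x)$ and $b\sin(2k\cdot x)$, with $k\in\Sigma$ and $b\in k^\perp$.

Fix $f_0\in Y^q$ and $\lambda\in DC$, and let $f=f_0+h$ with $h\in V$. The vectors $y_k=v_{(0,k)}$ and $y_k'=v_{(0,2k)}$ in $k^\perp$, for $k\in\Sigma$, are affine coordinates on $V$. Since $\Gamma_k$ is cubic in $k$,
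\[
M_*(\xi)=-4\sum_{k\in\Sigma}\frac{\Gamma_k\big(\xi;\,y_ky_k^T+4y_k'(y_k')^T\big)}{\zeta\cdot k}+\text{terms independent of }h .
\]
Let $V'\subset V$ be the open set of full measure on which $y_k$ and $y_k'$ are independent for every $k\in\Sigma$. On $V'$, each map $(y_k,y_k')\mapsto y_ky_k^T+4y_k'(y_k')^T$ is a submersion into the symmetric endomorphisms of $k^\perp$. By Lemma \ref{onto} and the choice of $\Sigma$, for every $\xi$ the map $h\mapsto M_*(\xi)$ is then a submersion from $V'$ into the four-dimensional space of endomorphisms of $\xi^\perp$. Consequently
\[
\{(h,\xi)\in V'\times\mathbb S^2:\ M_*(\xi)\in\R P_\xi\}
\]
is empty or a submanifold of dimension $\dim V+2-3<\dim V$. Its projection to $V$ has measure zero. By Lemma \ref{top}, $\lambda\in\Lambda(f_0+h)$ for almost every $h$.

This holds for every $\lambda\in DC$, and the condition is Borel in $(h,\lambda)$. Fubini's theorem gives $f_0+h\in\mathcal F$ for almost every $h$. In particular $\mathcal F$ is dense.

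For fixed $\lambda$, the condition $\lambda\in\Lambda(f)$ is open in $f$. By Fatou's lemma, $f\mapsto|\Lambda(f)|$ is lower semicontinuous. Thus $\mathcal F=\bigcap_{i\ge1}\{f:|\Lambda(f)|>|\OO|-1/i\}$ is a $G_\delta$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\mathcal F$ and $V$ from Proposition \ref{gen}, and let $f\in\mathcal F$. The Borel sets
\[
\Lambda_K=\{\lambda\in DC:\ \mu\le K,\ \min_\xi\disc M_*(\xi)\le-1/K\},\qquad K=1,2,\dots,
\]
increase to $\Lambda(f)$, which has full measure. Let $\lambda\in\Lambda_K\cap\OO_\ep$. By \eqref{blocks}, $\chi_j=\chi(M_\ep(j))$. By \eqref{key} and Lemma \ref{asym},
\begin{equation}\label{close}
\big||j|\ep^{-2}M_\ep(j)-M_*(j/|j|)\big|\le\ep^{1/2}+CK|j|^{-1}.
\end{equation}
In particular $\chi_j\le CK\ep^2/|j|$, which gives the upper bound in (2).

There is a spherical cap, of radius depending only on $K$, on which $\disc M_*\le-1/(2K)$. By \eqref{close}, there are $J_K$ and $\ep^{(K)}>0$ such that
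\[
\chi_j\ge\frac{\ep^2}{4\sqrt K\,|j|}
\]
whenever $j/|j|$ lies in this cap, $|j|\ge J_K$ and $\ep\le\ep^{(K)}$. Counting lattice points in the cone over the cap gives the lower bound in (2).

The same argument applied to $M(j)$ shows that $\sigma$ is bounded below by a positive constant depending only on $K$. By \eqref{key}, the infima over $j$ of $\disc M(j)$ and $\disc(\ep^{-2}M_\ep(j))$ differ by at most $CK\ep^{1/2}$. This proves (1).

We may take $\ep^{(K)}$ decreasing in $K$. The sets
\[
\OO_\ep^*=\OO_\ep\cap\bigcup_{K:\ \ep\le\ep^{(K)}}\Lambda_K
\]
have asymptotically full measure. For $\lambda\in\OO_\ep^*$, the argument above applies with the least $K$ such that $\lambda\in\Lambda_K$.
\end{proof}

By \eqref{zeq}, in the variable $Z=\Upsilon^{-1}w$ the equation for a perturbation of $u$ is
\begin{equation}\label{Zeq}
\partial_tZ+\zeta\cdot\nabla Z+BZ+\NN(Z,Z)=0,
\end{equation}
where
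\[
\NN(Z,Z')=U^{-1}\PP\big(\curl(UZ)\times G^{-1}UZ'\big).
\]

\begin{proof}[Proof of Corollary \ref{nonlinear}]
We use a bootstrap in the manner of \cite{gs}. Constants may depend on $u$. The Euler equations are locally well posed in $H^s_x$, and a solution continues as long as this norm is bounded, see e.g.\ \cite{mb}. By approximation we may assume that the datum is in $H_x^{s+1}$.

For all but finitely many $j$ we have $|B(j)|\le\chi_*/2$. Among the other blocks, those with $\chi_j=\chi_*$ have distinct eigenvalues on $j^\perp$. Hence the linear flow of \eqref{Zeq} has norm at most $C\ee^{\chi_*t}$ on $L^2_x$ for $t\ge0$. Moreover, by Lemma \ref{Nest},
\begin{equation}\label{energy}
\frac{\rm d}{{\rm d}t}\|Z\|_{H^s_x}\le\frac{\chi_*}2\|Z\|_{H^s_x}+C\|Z\|_{L^2_x}+C\|Z\|_{H^s_x}^2 .
\end{equation}

Put $\delta_t=\delta\ee^{\chi_*t}$, and let $Z_{\rm lin}$ be the linear solution with the same datum. Suppose that $\|Z(t)\|_{H^s_x}\le K\delta_t$ on an interval $[0,T]$. Duhamel's formula and Lemma \ref{Nest} give
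\begin{equation}\label{duh}
\|Z(t)-Z_{\rm lin}(t)\|_{L^2_x}\le CK^2\delta_t^2 .
\end{equation}
Inserting this in \eqref{energy}, we get $\|Z(t)\|_{H^s_x}\le C_1(\delta_t+K^2\delta_t^2)$, with $C_1$ independent of $K$. Take $K=3C_1$ and $c\le K^{-2}$. The assumed bound then improves to $\frac23K\delta_t$ as long as $\delta_t\le c$. This proves (1).

For (2), choose $j$ with $\chi_j=\chi_*$ and an eigenvector $b$ of $-B(j)$ whose eigenvalue has real part $\chi_*$. Take $Z(0)$ to be the multiple of $\operatorname{Re}(b\,\ee^{\ii j\cdot x})$ for which $\|w(0)\|_{H^s_x}=\delta$. Then $\|Z_{\rm lin}(t)\|_{L^2_x}=c_1\delta_t$, with $c_1>0$ independent of $\delta$. By \eqref{duh}, $\|Z(T_\delta)\|_{L^2_x}\ge c_1c/2$ if $c$ is small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
Here constants depend on $f$ and $\lambda$ but not on $\ep$. Both $y=u-\zeta$ and $y=u'-\zeta$ have zero mean and solve
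\[
y=\ep v-\D^{-1}\PP\dv(y\otimes y).
\]
Since $\lambda\in DC$, the operator $\D^{-1}\PP\dv$ loses $d+1$ derivatives. For $s=4d+5$ or $s=S$, it follows that
\[
\|y\|_{H^{s-d-1}}\le C\ep+C\|y\|_{L^\infty}\|y\|_{H^s}.
\]
If $\|y\|_{H^s}\le c$ with $c$ small, the last term is absorbed, and
\begin{equation}\label{boot}
\|y\|_{H^{s-d-1}}\le C\ep .
\end{equation}

(1) Use \eqref{boot} with $s=4d+5$ and subtract the two equations. We obtain first $\|u'-u\|_{H^{2d+3}}\le C\ep^2$, and then $\|u'-u\|_{H^{d+2}}\le C\ep^3$. Thus $Z'=\Upsilon^{-1}(u'-u)$ is $O(\ep^3)$ in $H^3_x$, uniformly in $\varphi$. The linearization at $u'$ is the linearization of \eqref{Zeq} at $Z'$. By \eqref{key} and Lemma \ref{Nest}, it has the form
\begin{equation}\label{pert}
\partial_tZ=-\zeta\cdot\nabla Z-\ii\ep^2MZ-\PP(b\cdot\nabla Z)+\mathcal E(t)Z .
\end{equation}
Here $M$ is the multiplier \eqref{M}, $b$ is real and divergence-free, $\|b\|_{H^3_x}\le C\ep^3$, and $\mathcal E(t)$ has norm at most $C\ep^{5/2}$ on $L^2_x$.

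Let $\mathcal H_+$ be spanned by the modes $Z_j\ee^{\ii j\cdot x}$ for which $Z_j$ is an eigenvector of $-\ii M(j)$ with eigenvalue of real part $\sigma$. It is nonzero, finite dimensional and invariant under complex conjugation. Let $\mathcal H_-$ be the complementary spectral subspace of the divergence-free fields.

Since $M(j)\to0$, we can modify the $L_x^2$ scalar product on finitely many blocks, independently of $\ep$, so that $\mathcal H_+\perp\mathcal H_-$ and, for some $\sigma'<\sigma$,
\[
\operatorname{Re}(-\ii MZ,Z)=\sigma|Z|^2\ \text{ on }\mathcal H_+,\qquad\operatorname{Re}(-\ii MZ,Z)\le\sigma'|Z|^2\ \text{ on }\mathcal H_- .
\]
The form $Q(Z)=|Z_+|^2-|Z_-|^2$ equals $-\|Z\|_{L_x^2}^2$ plus a form in finitely many modes. The term $\zeta\cdot\nabla$ does not contribute to $\dot Q$. The term $\PP(b\cdot\nabla Z)=\PP\dv(Z\otimes b)$ is skew-symmetric in $L_x^2$, and each of its low modes is $O(\ep^3\|Z\|_{L^2_x})$. Along $H_x^1$ solutions of \eqref{pert} we therefore have, for small $\ep$,
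\[
\tfrac12\dot Q\ge\ep^2\big(\sigma|Z_+|^2-\sigma'|Z_-|^2\big)-C\ep^{5/2}|Z|^2\ge(\sigma\ep^2-C\ep^{5/2})Q .
\]
A nonzero real datum in $\mathcal H_+$ gives the required solution.

(2) By \eqref{boot} with $s=S$, the function $Z=\Upsilon^{-1}(u'-u)$ is $O(\ep)$ in $H^{S-d-1}$. It solves $(\D+B)Z=-\NN(Z,Z)$ on $\T^d$. The mean of $aG^{-1}UZ$ equals that of $u'-u$, which is zero. Hence $|\hat Z(0)|\le o(1)\|Z\|_{H^0}$.

Put $s=d+3\tau/2$, so that $s+1\le S-d-1$. Theorem \ref{diag}(2), the tame product estimate and the embedding $H^d\subset C^1$ give
\[
\|Z\|_{H^d}\le C\ep^{-1/4}\|\NN(Z,Z)\|_{H^s}\le C\ep^{-1/4}\|Z\|_{H^{s+1}}\|Z\|_{H^d}\le C\ep^{3/4}\|Z\|_{H^d}.
\]
Therefore $Z=0$.
\end{proof}

\appendix

\section{The nonlinear term}

\begin{lemma}\label{Nest}
Let $Z,Z'$ be real divergence-free fields on $\T^3$, and put $b=G^{-1}UZ'$. Uniformly in $\varphi$ and $\ep$,
\begin{align}
\|\NN(Z,Z')-\PP(b\cdot\nabla Z)\|_{L^2_x}+\|\NN(Z',Z)\|_{L^2_x}&\le C\|Z'\|_{H^3_x}\|Z\|_{L^2_x},\label{N0}\\
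|(\NN(Z,Z),Z)_{H^s_x}|&\le C\|Z\|_{H^s_x}^3.\label{Ns}
\end{align}
In \eqref{Ns}, $s$ is an integer with $3\le s\le S-1$, and $Z\in H_x^{s+1}$.
\end{lemma}

\begin{proof}
The bound for $\NN(Z',Z)$ follows from $H^2_x\subset L^\infty_x$. For the other term in \eqref{N0}, use
\[
\PP(\curl z\times b)=\PP\big(b\cdot\nabla z+(\nabla b)^Tz\big),\qquad z=UZ .
\]
The operator $U$ commutes with $\PP$, and its commutator with $b\cdot\nabla$ is bounded by Lemma \ref{alg}(3). This proves \eqref{N0}.

Now take $Z'=Z$ and $|\alpha|\le s$. By the Leibniz rule, $\partial^\alpha\NN(Z,Z)-\NN(\partial^\alpha Z,Z)$ is a sum of terms
\[
A_1\PP\big(\curl(A_2\partial^{\alpha'}Z)\times\partial^{\alpha''}b\big),\qquad|\alpha'|\le s-1,\quad|\alpha'|+|\alpha''|\le s .
\]
Here $A_1$ and $A_2$ are $U^{-1}$ and $U$, or their iterated commutators with derivatives. They are bounded on $H_x^{s'}$, $0\le s'\le s$, because $\|U^{\pm1}\|_{0,2S}$ is bounded: the proof of Theorem \ref{diag}(1) applies with $2S$ in place of $S_1$, once $\kappa$ is large. The two factors of the cross product lie in Sobolev spaces with nonnegative indices whose sum is at least $s-1\ge2$. Hence each term is $O(\|Z\|^2_{H^s_x})$ in $L^2_x$.

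By \eqref{N0}, $\partial^\alpha\NN(Z,Z)$ equals $\PP(b\cdot\nabla\partial^\alpha Z)$ up to an error of the same size. This expression is orthogonal to $\partial^\alpha Z$, since $\dv b=0$. Summing over $\alpha$ gives \eqref{Ns}.
\end{proof}

\section{An example}\label{example}

Let $f=(\sin x_2,\sin x_3,0)$ and $\lambda\in DC$. Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis, and put $c_i=-\zeta_i^{-3}$. Formula \eqref{Mstar} gives
\[
M_*(\xi)=c_2\xi_1\,b_2\mathbf e_2^TP_\xi+c_3\xi_2\,b_3\mathbf e_3^TP_\xi,
\]
where
\[
b_2=(1-2\xi_2^2)\mathbf e_1+2\xi_1\xi_2\mathbf e_2-\xi_1\xi,\qquad b_3=(1-2\xi_3^2)\mathbf e_2+2\xi_2\xi_3\mathbf e_3-\xi_2\xi .
\]
We have $\mathbf e_2\cdot b_2=\xi_1\xi_2$, $\mathbf e_3\cdot b_3=\xi_2\xi_3$, $\mathbf e_3\cdot b_2=-\xi_1\xi_3$ and $\mathbf e_2\cdot b_3=\xi_1^2-\xi_3^2$. Therefore
\[
\disc M_*(\xi)=\xi_2^2(c_2\xi_1^2-c_3\xi_2\xi_3)^2-4c_2c_3\,\xi_1^2\xi_2\xi_3(\xi_1^2-\xi_3^2).
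\]
Near $\xi=(4/5,0,3/5)$ this is negative when $\xi_2$ is small and has the sign of $c_2c_3$. Thus $\Lambda(f)=DC$, and $f\in\mathcal F$.

\end{document}
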